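\documentclass[12pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,hyperref,times}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tail}{tail}

\begin{document}

\title[Asymptotically sharp dimension bounds]{Asymptotically sharp dimension bounds for polynomial growth harmonic functions on manifolds with nonnegative Ricci curvature}
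\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $h_d(M)$ be the dimension of the space of harmonic functions of growth order at most $d$ on a complete manifold $M^n$ with nonnegative Ricci curvature. Yau asked whether $h_d(M^n)\le h_d(\R^n)$, and recent examples show that this can fail for integer $d$. We prove that the comparison is nevertheless correct to leading order in high dimensions: for each integer $d$, we have $h_d(M^n)\le(1+o(1))\,h_d(\R^n)$ as $n\to\infty$, uniformly over all such manifolds. The same holds with $n$ replaced by the order of volume growth. As a consequence, we obtain an asymptotically sharp bound for the number of eigenvalues of a closed manifold with $\Ric\ge n-1$ up to any fixed level of the round sphere.
\end{abstract}
\maketitle

\section{Introduction}

Function theory on complete manifolds with nonnegative Ricci curvature is modeled on that of Euclidean space. Yau \cite{Y1} proved that positive harmonic functions on such a manifold are constant, and the gradient estimate of Cheng and Yau \cite{CY} extends this to functions of sublinear growth. The next objects to study are the spaces
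\[
\mathcal H_d(M):=\{u:\ \Delta u=0,\ |u|\le C(1+r)^d \text{ for some } C\},\qquad h_d(M):=\dim\mathcal H_d(M),
\]
where $r$ is the distance to a base point $o$. For $M^n$ complete with $\Ric\ge0$, Yau \cite[Problem 48]{Y2} asked:
\begin{enumerate}
\item[Q1] Is $h_d(M)$ finite?
\item[Q2] Is $h_d(M^n)\le h_d(\R^n)$?
\end{enumerate}
For a fixed integer $d\ge1$, the Euclidean count is
\begin{equation}\label{eq:euclid}
h_d(\R^n)=\binom{n+d-1}{d}+\binom{n+d-2}{d-1}\sim\frac{n^d}{d!}\qquad\text{as }n\to\infty .
\end{equation}

Colding and Minicozzi \cite{CM1} answered {\bf Q1}, and the bound $h_d(M^n)\le C(n)d^{n-1}$ is due to them \cite{CM2} and to Li \cite{L}. The power of $d$ is optimal. However, $C(n)$ comes from doubling, Poincar\'e and mean value inequalities whose constants are exponential in $n$, so the bound is far from \eqref{eq:euclid}.

For {\bf Q2}, Li and Tam gave positive answers when $d=1$ \cite{LT1} and when $n=2$ \cite{LT2}. Later positive results need more geometry. Lin, Wang and Xu \cite{LWX} treated three-manifolds with nonnegative sectional curvature and Euclidean volume growth, and Cai and Lai \cite{CL} treated locally conformally flat manifolds. Huang \cite{H} studied the limit $d\to\infty$ under Euclidean volume growth and uniqueness of the tangent cone at infinity. In general the answer is negative. Donnelly \cite{D} showed this for some $d\in(1,2)$, and two recent preprints of OpenAI \cite{O1,O2} give counterexamples with $d$ an integer. In \cite{O2} the ratio $h_d(M^3)/h_d(\R^3)$ exceeds any given $c<9/4$ for all large $d$, with $M$ depending on $d$. Thus the comparison is not even asymptotically true, uniformly in $M$, as $d\to\infty$.

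We show that it is asymptotically true as $n\to\infty$, with no hypothesis besides the one in Yau's question.

\begin{theoremx}\label{thm:A}
For every integer $d\ge1$ and every $\varepsilon>0$ there is $n_0=n_0(d,\varepsilon)$ such that every complete manifold $M^n$ with $\Ric\ge0$ and $n\ge n_0$ satisfies
\[
h_d(M^n)\le(1+\varepsilon)\,h_d(\R^n).
\]
\end{theoremx}

The theorem of Li and Tam \cite{LT1} says more precisely that $h_1(M)\le k+1$ if $\vol B(o,R)=O(R^k)$. Theorem \ref{thm:A} is the case $k=n$ of the following asymptotic extension of their result to all degrees.

\begin{theoremx}\label{thm:B}
For every real $d\ge1$ and every $\varepsilon>0$ there is $k_0=k_0(d,\varepsilon)$ with the following property. Let $M$ be a complete manifold of any dimension with $\Ric\ge0$, and suppose that $\vol B(o,R)=O(R^k)$ as $R\to\infty$ for some real $k\ge k_0$. Then
\[
h_d(M)\le
\begin{cases}
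(1+\varepsilon)\,k^d/d!&\text{if } d\in\mathbb Z,\\
\varepsilon\,k^d&\text{if } d\notin\mathbb Z.
\end{cases}
\]
\end{theoremx}

In particular, for integer $d$ and fixed $\theta<1$, the exact inequality in {\bf Q2} holds for all large $n$ if the volume growth is $O(R^{\theta n})$.

The compact counterpart of {\bf Q2} concerns a closed manifold $\Sigma^n$ with $\Ric\ge n-1$; see \cite{CM2}. Let $\mathcal N_\Sigma(\Lambda)$ be the number of eigenvalues of $-\Delta_\Sigma$ in $[0,\Lambda]$, with multiplicity. Individual eigenvalues of $\Sigma$ can lie below those of the unit sphere \cite{A,LWX}. Lin, Wang and Xu asked whether $\mathcal N_\Sigma\le\mathcal N_{\mathbb S^n}$ still holds at the eigenvalues of the sphere, and proved this for $n=2$. We obtain it to leading order for large $n$.

\begin{theoremx}\label{thm:C}
For every integer $d\ge1$ and every $\varepsilon>0$ there is $n_0=n_0(d,\varepsilon)$ such that every closed manifold $\Sigma^n$ with $\Ric\ge n-1$ and $n\ge n_0$ satisfies
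\[
\mathcal N_\Sigma\bigl(d(d+n-1)\bigr)\le(1+\varepsilon)\,\mathcal N_{\mathbb S^n}\bigl(d(d+n-1)\bigr).
\]
\end{theoremx}

The proofs are by contradiction and give no explicit $n_0$ or $k_0$. They do not determine the pairs $(n,d)$ for which {\bf Q2} holds exactly. Also, near equality does not force closeness to the model: the ratio tends to $1$ for $\R^{n-1}\times\mathbb S^1$ in Theorem \ref{thm:A}, and for $\mathbb{RP}^n$ with $d$ even in Theorem \ref{thm:C}.

Here is the idea of the proof. Suppose that there are at least $ck^d$ independent functions in $\mathcal H_d(M)$, and collect them into a harmonic map $F$ to a Euclidean space. At most scales, after a small proportion of the functions is discarded, the differential of $F$ is dominated by the Fisher metric of the heat kernel at a much larger scale. Two monotonicity properties show that this metric has essentially at most $k$ directions, and that these are spanned by gradients of almost linear functions. We then differentiate $F$ repeatedly with respect to these functions. The derivatives commute up to small errors, so the Taylor coefficients of order $d$ are symmetric tensors in about $k$ variables. This gives the constant $1/d!$. The functions are almost linear only on average over the $k$ directions. That is enough because the derivative of $F$ is spread out: no single direction carries more than a fraction $O(1/k)$ of it.

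Several ingredients have earlier sources. Selecting scales by the growth of a Gram determinant goes back to \cite{CM1,L}. Random walk distributions and entropy were used to count harmonic functions of linear growth by Benjamini, Duminil-Copin, Kozma and Yadin \cite{BDKY}. Ge \cite{G} used the Fisher metric of the heat kernel to measure the large-scale dimension under $\Ric\ge0$. For the Ricci flow, Chow and Koirala \cite{CK} proved its monotonicity and built splitting maps from its large eigenvalues. Lemma \ref{lem:fisher}(1),(2) and Lemma \ref{lem:chart} are static relatives of their results, with the constants independent of the dimension. Bertrand and Fathi \cite{BF} showed that an almost linear function produces eigenvalues near every integer; we need a statement in the converse direction.

The paper is organized as follows. Section \ref{sec:heat} collects heat kernel estimates. Section \ref{sec:fisher} studies the Fisher metric and constructs the almost linear functions. Section \ref{sec:taylor} proves the Taylor expansion. Theorems \ref{thm:A} and \ref{thm:B} are proved in Section \ref{sec:count}, and Theorem \ref{thm:C} in Section \ref{sec:closed}.

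\section{Heat kernel estimates}\label{sec:heat}

\subsection{Notation and known inequalities}
Throughout, $M^n$ is complete and connected with $\Ric\ge0$. Let $P_t=e^{t\Delta/2}$, with kernel $p_t$, and let $X_t$ be Brownian motion, with filtration $\F_t$. We write $\E_y$ for the expectation when $X_0=y$, and $\E=\E_o$. We apply $P_t$ only to functions with sufficient Gaussian integrability, usually of polynomial growth. The Gaussian bounds of Li and Yau \cite{LY} and the gradient bound of \cite{K} justify differentiation under the integral and integration by parts. They also show that $\nabla_y\log p_t(y,z)$ has at most linear growth in $z$. A harmonic function $u$ of polynomial growth satisfies $P_tu=u$.

We use the following dimension-free consequences of $\Ric\ge0$. They are the local Poincar\'e inequality and its reverse, Wang's Harnack inequality \cite{W} and its logarithmic form, local hypercontractivity, and Gaussian concentration; see \cite[\S4.7 and \S\S5.4--5.6]{BGL}.
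\begin{gather}
t|\nabla P_tf|^2\le P_t(f^2)-(P_tf)^2\le tP_t|\nabla f|^2,\label{eq:poincare}\\
(P_tf(y))^2\le e^{r(y)^2/t}P_t(f^2)(o),\qquad \int p_t(y,z)\log\frac{p_t(y,z)}{p_t(o,z)}\dd z\le\frac{r(y)^2}{2t},\label{eq:harnack}\\
\bigl(P_t((P_{2t}f)^4)\bigr)^{1/2}\le P_{3t}(f^2),\label{eq:hyper}\\
\E\exp\bigl(\theta(r(X_t)-\E r(X_t))\bigr)\le e^{\theta^2t/2}\qquad(\theta\in\R).\label{eq:conc}
\end{gather}

For a linear map $A$ between Euclidean spaces, $|A|$, $|A|_{\op}$ and $|A|_{\tr}$ are the Hilbert--Schmidt, operator and trace norms. We identify scalars with multiples of the identity, and symmetric operators with quadratic forms. We shall use
\begin{equation}\label{eq:square}
|AA^*-BB^*|_{\tr}\le|A-B|\,(|A|+|B|),
\end{equation}
and Bessel's inequality for random vectors $\xi,\zeta$:
\begin{equation}\label{eq:bessel}
\E[\xi\xi^*]\le c\quad\Longrightarrow\quad|\E[\zeta\xi^*]|^2\le c\,\E|\zeta|^2 .
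\end{equation}

Let $H$ be a finite-dimensional Euclidean space. We call $u$ \emph{caloric on} $[0,T]$ if $u(t,\cdot)=P_{T-t}f$ for some measurable $f:M\to H$ of polynomial growth. Thus $(\partial_t+\frac12\Delta)u=0$ for $t<T$, and $u_t:=u(t,X_t)$ is a martingale. We write $Du_t:T_{X_t}M\to H$ for the spatial differential at $(t,X_t)$.

For $s\le t$, let $Q_{s,t}:T_{X_t}M\to T_{X_s}M$ be the parallel transport along $X$ damped by $\frac12\Ric$. It depends only on the path during $[s,t]$, and $|Q_{s,t}|_{\op}\le1$. The standard derivative formula (see \cite{EL}) reads
\begin{equation}\label{eq:damped}
Du_s=\E[Du_t\,Q_{s,t}^*\mid\F_s],\qquad s\le t<T .
\end{equation}
Together with It\^o's formula and Bochner's formula, it gives
\begin{gather}
\frac{\dd}{\dd t}\E[u_tu_t^*]=\E[Du_tDu_t^*],\quad\text{and this operator is nondecreasing in }t,\label{eq:convex}\\
\E\int_0^t|\nabla^2u|^2(s,X_s)\dd s\le\E|Du_t|^2-|Du_0|^2 .\label{eq:bochner}
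\end{gather}
These hold for any starting point.

\subsection{Mean square displacement}
The role of the dimension at time $t$ will be played by
\[
\kappa(t):=t^{-1}\,\E\,r(X_t)^2 .
\]
By \eqref{eq:conc}, the variable $\xi=r(X_t)-\E r(X_t)$ satisfies $\E e^{\xi^2/4t}\le\sqrt2$. Since $r(X_t)^2\le2t\kappa(t)+2\xi^2$, we get
\begin{equation}\label{eq:expmoment}
\E\exp\bigl(\alpha\,r(X_t)^2/t\bigr)\le2e^{2\alpha\kappa(t)},\qquad 0\le\alpha\le1/8 .
\end{equation}
The volume growth hypothesis is used only in the next lemma.

\begin{lemma}\label{lem:kappa}
If $\vol B(o,R)=O(R^k)$, then $\int_1^T\kappa(t)\,t^{-1}\dd t\le k\log T+C$ for all $T\ge1$, where $C$ is independent of $T$.
\end{lemma}

\begin{proof}
Let $p=p_t(o,\cdot)$ and $\mathcal S(t)=-\int p\log p$, so that $2\mathcal S'=\int|\nabla p|^2/p$. Then
\[
(t\kappa)'=-\int r\langle\nabla r,\nabla p\rangle\le\sqrt{t\kappa}\,\sqrt{2\mathcal S'}\le\tfrac12\kappa+t\mathcal S',
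\]
that is, $\kappa/t\le2(\mathcal S-\kappa)'$. By Jensen's inequality, $\mathcal S(T)-\kappa(T)\le\log\int e^{-r^2/T}\le\frac k2\log T+C$. Integrating over $[1,T]$ proves the lemma.
\end{proof}

\subsection{Change of base point}
Conditioning on a short initial piece of the path has little effect on covariances.

\begin{lemma}\label{lem:base}
Let $\Phi:M\to H$ be smooth, with $\Phi$ and $D\Phi$ of polynomial growth. For $y\in M$ and $0<s<t$,
\[
\E_y\bigl|P_{t-s}(\Phi\Phi^*)(X_s)-P_t(\Phi\Phi^*)(y)\bigr|_{\tr}\le4\bigl(s\,P_t|D\Phi|^2(y)\,P_t|\Phi|^2(y)\bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Fix $\epsilon>0$ and put $S=(P_{t-s}(\Phi\Phi^*)+\epsilon)^{1/2}$. For $v\in T_zM$, the derivative formula \eqref{eq:damped}, which holds up to the terminal time for such data, gives
\[
S\,\nabla_vS+\nabla_vS\,S=A_vS+SA_v^*,\qquad A_v:=\E_z\bigl[D\Phi(Q_{0,t-s}^*v)\,(S(z)^{-1}\Phi(X_{t-s}))^*\bigr].
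\]
In an eigenbasis of $S(z)$, the entry $(\nabla_vS)_{ij}$ is therefore a convex combination of $(A_v)_{ij}$ and $(A_v)_{ji}$. Hence $|\nabla_vS|^2\le2|A_v|^2$. Applying \eqref{eq:bessel} and summing over an orthonormal basis of $T_zM$, we get $|\nabla S|^2\le2P_{t-s}|D\Phi|^2$. If $X'$ is an independent copy of $X$, then \eqref{eq:poincare} yields
\[
\E_y|S(X_s)-S(X_s')|^2\le4s\,P_t|D\Phi|^2(y).
\]
The left side of the lemma is at most $\E_y|S(X_s)^2-S(X'_s)^2|_{\tr}$. Now apply \eqref{eq:square} and the Cauchy--Schwarz inequality, and let $\epsilon\to0$.
\end{proof}

\section{The Fisher metric and almost linear functions}\label{sec:fisher}

For $0\le t<T$ define
\[
U_t^T:=\nabla_z\log p_{T-t}(z,X_T)\big|_{z=X_t},\qquad I_T(y):=\E_y\bigl[U_0^T(U_0^T)^*\bigr],\qquad J_T(y):=T\,I_T(y).
\]
The operator $J_T(y)$ on $T_yM$ is the normalized Fisher metric of the heat kernel. On $\R^n$ it is the identity. By the Markov property, $\E[U_t^T(U_t^T)^*\mid\F_t]=I_{T-t}(X_t)$. If $u$ is caloric on $[0,T]$, differentiation under the integral gives
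\begin{equation}\label{eq:score}
Du_t=\E\bigl[u_T\,(U_t^T)^*\mid\F_t\bigr].
\end{equation}

\subsection{Monotonicity and a trace bound}

\begin{lemma}\label{lem:fisher}
\begin{enumerate}
\item For $0<s\le T$ we have $0\le J_T\le J_s\le1$.
\item For any starting point and $0<t<T$, we have $U_0^T=\E[Q_{0,t}U_t^T\mid X_T]$. The expectations of $\tr I_{T-t}(X_t)$ and $\tr I_{T-t}(X_t)^2$ are nondecreasing in $t\in[0,T)$.
\item For $0\le t<\rho<T$,
\[
\E\tr I_{T-t}(X_t)\le\frac{\rho\,\kappa(\rho)}{(\rho-t)(T-\rho)} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix $y$ and a unit vector $v\in T_yM$. Let $u$ be the caloric function with $u_T=\langle U_0^T,v\rangle$. Then $u_0=0$, and $Du_0(v)=\E_yu_T^2=I_T(v,v)$. The first inequality in \eqref{eq:poincare} gives $TI_T(v,v)^2\le I_T(v,v)$, so $J_T\le1$. Applying \eqref{eq:score} on $[0,s]$, we get
\begin{equation}\label{eq:CR}
I_T(v,v)^2\le I_s(v,v)\,\E_yu_s^2 .
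\end{equation}
By \eqref{eq:convex}, $\E_yu_s^2\le(s/T)I_T(v,v)$. Hence $J_T\le J_s$.

(2) Let $u$ be caloric with terminal value $f\in C_c^\infty(M)$. By \eqref{eq:score} and \eqref{eq:damped},
\[
\E_y[f(X_T)U_0^T]=\nabla u_0=\E_y[Q_{0,t}\nabla u_t]=\E_y[f(X_T)\,Q_{0,t}U_t^T].
\]
This is the first claim. It implies $I_T(y)\le\E_y[Q_{0,t}I_{T-t}(X_t)Q_{0,t}^*]$. On nonnegative operators, $\tr A$ and $\tr A^2$ are monotone and convex, and they do not increase when $A$ is replaced by $QAQ^*$ with $|Q|_{\op}\le1$. This compares time $0$ with time $t$, and the Markov property compares any two times.

(3) For fixed $z$, the process $Z_s=p_{T-s}(X_s,z)/p_T(o,z)$ is a bounded positive martingale on $[0,\rho]$. Apply It\^o's formula to $Z\log Z$ and integrate against $p_T(o,z)\dd z$. This gives
\[
\frac12\int_0^\rho\E\tr I_{T-s}(X_s)\dd s=\E\int p_{T-\rho}(X_\rho,z)\log\frac{p_{T-\rho}(X_\rho,z)}{p_T(o,z)}\dd z .
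\]
Since $p_T(o,\cdot)=\E\,p_{T-\rho}(X_\rho,\cdot)$, the right side does not decrease if the denominator is replaced by the probability density $p_{T-\rho}(o,\cdot)$. By \eqref{eq:harnack} it is therefore at most $\rho\kappa(\rho)/(2(T-\rho))$. Restrict the left side to $[t,\rho]$ and use (2).
\end{proof}

\subsection{Effective rank}
For a nonnegative operator $A$, let $\tail_m(A)$ be the sum of its eigenvalues other than the $m$ largest. It is monotone in $A$. The next lemma says that if $J_s$ changes little over a long range of $s$, then it is close to an operator whose rank is controlled by Lemma \ref{lem:fisher}(3).

\begin{lemma}\label{lem:rank}
Let $y\in M$, $s>0$, $\lambda\ge20$ and $T=\lambda^2s$. Let $m\ge0$ be the least integer with
\[
\tail_m(J_T(y))\le\lambda\tr\bigl(J_s(y)-J_T(y)\bigr).
\]
Then $m\le(1-10/\lambda)^{-2}\,T\,\E_y\tr I_{T-s}(X_s)$.
\end{lemma}

\begin{proof}
Let $v_i$ be an orthonormal eigenbasis of $J_T(y)$, with eigenvalues $\mu_i$. Call $i$ good if $\mu_i>0$ and $J_s(v_i,v_i)\le(1+1/\lambda)\mu_i$. Every other index satisfies $\mu_i\le\lambda(J_s-J_T)(v_i,v_i)$. Since $J_s\ge J_T$, it follows that $m$ is at most the number $m'$ of good indices.

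Let $Y$ be the $\R^{m'}$-valued caloric function on $[0,T]$ whose terminal components are $T\mu_i^{-1/2}\langle U_0^T,v_i\rangle$, for $i$ good. Then $Y_0=0$ and $\E_y[Y_TY_T^*]=T$. By \eqref{eq:CR}, $\E_y|Y_s|^2\ge(1-1/\lambda)m's$. So by \eqref{eq:convex}, the matrix $G=DY_sDY_s^*$ satisfies
\begin{equation}\label{eq:Glower}
\E_y\tr G\ge(1-1/\lambda)\,m' .
\end{equation}

Next we bound $G$ from above. Put $C=\E_y[Y_{T/2}Y_{T/2}^*\mid\F_s]$. By \eqref{eq:poincare}, we have $(T/2-s)G\le C$ and $\E_y|DY_{T/2}|^2\le2m'$. By \eqref{eq:convex}, $\E_yC\le T/2$. Thus
\[
G-1\le(1-2\lambda^{-2})^{-1}\Bigl(2\lambda^{-2}+\frac2T(C-\E_yC)\Bigr).
\]
Lemma \ref{lem:base} gives $\E_y|C-\E_yC|_{\tr}\le4m'T/\lambda$, and hence $\E_y\tr(G-1)_+\le9m'/\lambda$.

Since $\sqrt x\ge x-(x-1)_+$, this and \eqref{eq:Glower} imply $\E_y|DY_s|_{\tr}\ge(1-10/\lambda)m'$. On the other hand, \eqref{eq:score} gives
\[
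\E_y|DY_s|_{\tr}\le\E_y\bigl[|Y_T|\,|U_s^T|\bigr]\le\bigl(m'\,T\,\E_y\tr I_{T-s}(X_s)\bigr)^{1/2}.
\]
Comparing the two bounds proves the lemma.
\end{proof}

\subsection{Construction of almost linear functions}
Let $Y$ be $\R^m$-valued and caloric on an interval $[0,T]$ with $T>\tau$. We call $Y$ an \emph{$(m,\delta)$-chart at $y$ on $[0,\tau]$} if, for Brownian motion started at $y$,
\[
DY_0DY_0^*=1\qquad\text{and}\qquad\E_y|DY_\tau|^2\le m+\delta .
\]
No injectivity is assumed, and $\delta$ will be small only in comparison with $k$. Since $m\le n$, we may choose a measurable polar decomposition $DY=(DY\,DY^*)^{1/2}e$ with $ee^*=1$. We write $e_t=e(t,X_t)$. For $0\le s\le t\le\tau$,
\begin{equation}\label{eq:chart}
\E_y|DY_tQ_{s,t}^*-DY_s|^2\le\delta,\qquad\E_y\int_0^\tau|\nabla^2Y|^2\dd t\le\delta,\qquad\E_y|DY_t-e_t|^2\le\delta .
\end{equation}
Indeed, $m\le\E_y|DY_t|^2\le m+\delta$ by \eqref{eq:convex}. So the first two bounds follow from \eqref{eq:damped} and \eqref{eq:bochner}. For the third, $|DY-e|^2=|DY|^2-2|DY|_{\tr}+m$, and $\E_y|DY_t|_{\tr}\ge|DY_0|_{\tr}=m$ by \eqref{eq:damped}.

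\begin{lemma}\label{lem:chart}
Let $y\in M$, $0<\tau\le T/2$ and $\theta>0$. Put
\[
J=J_T(y),\qquad\tilde J=T\,I_{T-\tau}(X_\tau),\qquad\eta=\E_y\tr(\tilde J+\tilde J^2)-\tr(J+J^2).
\]
Let $\pi$ be the projection onto the span of $m$ orthonormal eigenvectors of $J$ with eigenvalues at least $\theta$. Then there is an $(m,\delta)$-chart at $y$ on $[0,\tau]$, with $\delta=\theta^{-2}(6\eta+3\sqrt{\eta\tr J})$, such that
\begin{equation}\label{eq:capture}
\E_y\tr\bigl(\tilde J(1-e_\tau^*e_\tau)\bigr)\le\tr\bigl(J(1-\pi)\bigr)+\eta+6\sqrt{\delta\tr J}.
\end{equation}
\end{lemma}

\begin{proof}
Write $Q=Q_{0,\tau}$ and $U_t=U_t^T$. By Lemma \ref{lem:fisher}, we have $\tilde J\le2$, both $\E_y\tr\tilde J-\tr J$ and $\E_y|\tilde J|^2-|J|^2$ lie in $[0,\eta]$, and
\[
\E_y|U_0-QU_\tau|^2=\E_y|QU_\tau|^2-\E_y|U_0|^2\le\eta/T .
\]
Let $\hat Y$ be the $T_yM$-valued caloric function with $\hat Y_T=TU_0$. By \eqref{eq:score},
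\[
D\hat Y_0=J,\qquad D\hat Y_\tau=Q\tilde J+T\,\E_y[(U_0-QU_\tau)U_\tau^*\mid\F_\tau].
\]
By \eqref{eq:bessel}, the last term has mean square at most $2\eta$. Using $|J|^2\le\tr J$, we obtain
\begin{equation}\label{eq:defect}
\E_y|D\hat Y_\tau|^2-|D\hat Y_0|^2\le\bigl(\sqrt{|J|^2+\eta}+\sqrt{2\eta}\bigr)^2-|J|^2\le6\eta+3\sqrt{\eta\tr J}.
\end{equation}
Identify the range of $\pi$ with $\R^m$, and set $Y=J^{-1}\pi\hat Y$, the inverse being taken on that range. Then $DY_0=\pi$. Each component of $\hat Y$ in an eigenbasis of $J$ contributes a nonnegative amount to the left side of \eqref{eq:defect}. Hence $Y$ is an $(m,\delta)$-chart.

Since $\E_y[DY_\tau Q^*]=\pi$ and $|\pi Q|^2\le m$, expanding the square gives $\E_y|DY_\tau-\pi Q|^2\le\delta$. With \eqref{eq:chart}, this yields $\E_y|(e_\tau-\pi Q)\tilde J^{1/2}|^2\le8\delta$. Moreover,
\[
\E_y|\pi Q\tilde J^{1/2}|^2=T\,\E_y|\pi QU_\tau|^2\ge T\,\E_y|\pi U_0|^2=\tr(J\pi).
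\]
By the triangle inequality, $\E_y|e_\tau\tilde J^{1/2}|^2\ge\tr(J\pi)-2\sqrt{8\delta\tr J}$. Subtracting this from $\E_y\tr\tilde J\le\tr J+\eta$ proves \eqref{eq:capture}.
\end{proof}

\section{Taylor expansion in almost linear functions}\label{sec:taylor}

In this section all data belong to a sequence along which a parameter $k$ tends to infinity. The symbols $O$ and $o$ refer to this sequence. The dimensions of $M$ and $H$ are arbitrary, and the integer $q\ge1$ is fixed.

\begin{proposition}\label{prop:taylor}
Let $Y$ be an $(m,\delta)$-chart at $y\in M$ on $[0,\tau]$, with $m=O(k)$ and $\delta=o(k)$. Let $F:M\to H$ be harmonic of polynomial growth. Suppose that a measurable map $w:M\to\operatorname{Hom}(\R^m,H)$ satisfies
\begin{equation}\label{eq:adapted}
\tau\sup_M|w|_{\op}^2=O(1/k),\qquad\tau\,\E_y|DF(X_\tau)-w(X_\tau)e_\tau|^2=o(1).
\end{equation}
Then there are nonnegative operators $K_0,\dots,K_q$ and $R(t)$ on $H$, with
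\[
\rank K_j\le\dim\Sym^j\R^m,\qquad R(t/2)\le2^{-q-1}R(t),
\]
such that
\[
\sup_{0\le t\le\tau/2}\Bigl|P_t(FF^*)(y)-\sum_{j=0}^qt^jK_j-R(t)\Bigr|_{\tr}=o(1).
\]
\end{proposition}

\begin{proof}
After rescaling, $\tau=2$. Put $h=1/(2q+2)$. We say that $A\approx B$ at time $t$ if $\E_y|A-B|^2(t,X_t)=o(1)$. Let $H_j=H\otimes(\R^m)^{\otimes j}$, and identify $H_j$ with $\operatorname{Hom}(\R^m,H_{j-1})$ through the last factor. Let $\Sym$ denote symmetrization over the factors $\R^m$.

Set $W^0=F$. For $1\le j\le q+1$ we construct times $\tau_j\in[2-2(j-1)h,\,2]$, maps $w^j:M\to H_j$, and caloric functions $W^j(t,\cdot)=P_{\tau_j-t}w^j$ such that:
\begin{enumerate}
\item[(a)] $\sup_M|w^j|_{\op}^2=O(1/k)$, where $w^j$ is viewed as a map $\R^m\to H_{j-1}$;
\item[(b)] $DW^{j-1}\approx w^je$ at time $\tau_j$;
\item[(c)] $w^j\approx\Sym w^j$ at time $\tau_j$.
\end{enumerate}
For $j=1$, take $\tau_1=2$ and $w^1=w$. Assume (a)--(c) for some $j$, and abbreviate $W=W^j$.

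{\bf Step 1: property (b) persists at earlier times.}
The bound (a) also holds for $W$. By \eqref{eq:chart}, we may therefore interchange $e$ and $DY$ after multiplication by $w^j$ or $W$, at a cost $O(\delta/k)=o(1)$ in mean square. Let $\omega=DW^{j-1}-W\,DY$. For $t<\tau_j$ and $Q=Q_{t,\tau_j}$, formula \eqref{eq:damped} gives
\[
\omega_t=\E_y\Bigl[\bigl(DW^{j-1}_{\tau_j}-w^jDY_{\tau_j}\bigr)Q^*+w^j\bigl(DY_{\tau_j}Q^*-DY_t\bigr)\Bigm|\F_t\Bigr],
\]
where $w^j$ is evaluated at $X_{\tau_j}$. By (a), (b) and \eqref{eq:chart},
\begin{equation}\label{eq:omega}
\omega\approx0\quad\text{and}\quad DW^{j-1}\approx W^je,\qquad\text{uniformly for }0\le t<\tau_j .
\end{equation}

{\bf Step 2: the mixed derivatives almost commute.}
Let $t\le\tau_j-h$, and let $v_a$ be an orthonormal basis of $T_zM$. For $\xi\in\R^m$ and a linear map $S:T_zM\to\R^m$, we have at $(t,z)$
\begin{equation}\label{eq:spread}
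\sum_a|(\nabla_{v_a}W)\xi|^2\le O(1/k)\,|\xi|^2,\qquad\Bigl|\sum_a(\nabla_{v_a}W)Sv_a\Bigr|^2\le O(1/k)\,|S|^2,
\end{equation}
uniformly in $(t,z)$. The first bound follows from (a) and \eqref{eq:poincare}. For the second, \eqref{eq:score} shows that the sum equals $\E_z[w^j(X_{\tau_j-t})\,S\,U]$, where $U=U_0^{\tau_j-t}$. Moreover $\E_z|SU|^2\le|S|^2/h$ by Lemma \ref{lem:fisher}(1).

A caloric function $u$ satisfies $(\partial_t+\frac12\Delta)Du=\frac12Du\circ\Ric$, where $\Delta$ is the connection Laplacian. Hence
\[
(\partial_t+\tfrac12\Delta)\omega=\tfrac12\,\omega\circ\Ric-\Xi,\qquad\Xi(v):=\sum_a(\nabla_{v_a}W)\,\nabla^2Y(v_a,v),
\]
and therefore $(\partial_t+\frac12\Delta)|\omega|^2\ge|\nabla\omega|^2-2|\omega||\Xi|$. By \eqref{eq:spread} and \eqref{eq:chart}, we have $\E_y\int_0^{\tau_j-h}|\Xi|^2\dd t=O(\delta/k)$. Apply It\^o's formula up to the exit time from a large ball, and let the radius tend to infinity, using that $\omega$ has polynomial growth. With \eqref{eq:omega} we get
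\[
\E_y\int_0^{\tau_j-h}|\nabla\omega|^2\dd t\le\E_y|\omega_{\tau_j-h}|^2+2\,\E_y\int_0^{\tau_j-h}|\omega||\Xi|\dd t=o(1).
\]
So we can choose $\tau_{j+1}\in[\tau_j-2h,\tau_j-h]$ at which $\nabla\omega\approx0$.

The Hessians of $W^{j-1}$ and $Y$ are symmetric, so
\[
(\nabla_v\omega)(v')-(\nabla_{v'}\omega)(v)=(\nabla_{v'}W)DY(v)-(\nabla_vW)DY(v').
\]
By \eqref{eq:chart} and the first bound in \eqref{eq:spread}, we may replace $DY$ by $e$ on the right. Thus the $H_{j-1}$-valued bilinear form $\mathcal B(v,v')=(\nabla_vW)\,ev'$ and its transpose satisfy
\begin{equation}\label{eq:sym}
\mathcal B\approx\mathcal B^{\mathsf T}\quad\text{at time }\tau_{j+1}.
\end{equation}

{\bf Step 3: the next derivative.}
At time $\tau_{j+1}$, define $w^{j+1}:M\to\operatorname{Hom}(\R^m,H_j)$ by
\[
\bigl(w^{j+1}\xi\bigr)\zeta:=(\nabla_{e^*\zeta}W)\,\xi=\mathcal B(e^*\zeta,e^*\xi),\qquad\xi,\zeta\in\R^m .
\]
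The order of the two arguments is chosen so that (a) follows from the first bound in \eqref{eq:spread}. Since
\[
(\nabla_vW)\zeta=\mathcal B(v,e^*\zeta),\qquad\bigl(w^{j+1}ev\bigr)\zeta=\mathcal B(e^*\zeta,v),
\]
property (b) follows from \eqref{eq:sym}.

For (c), note that \eqref{eq:sym} makes $w^{j+1}$ symmetric in its last two slots, up to $\approx$. Also, (c) for $w^j$ and \eqref{eq:poincare} give $D(W-\Sym W)\approx0$ at time $\tau_{j+1}$. So $w^{j+1}$ is symmetric up to $\approx$ in all the slots other than that of $\zeta$. These permutations generate the symmetric group on $j+1$ letters, which proves (c). The induction is complete.

{\bf Step 4: the expansion.}
View $W^j$ as a map $(\R^m)^{\otimes j}\to H$, and let $C_j(t)=\E_y[W^j_t(W^j_t)^*]$, an operator on $H$. It is defined on $[0,1]$ because $\tau_j>1$, and $C_0(t)=P_t(FF^*)(y)$. For $j\ge1$, property (a) and $m=O(k)$ give $|W^j|=O(1)$. Since $ee^*=1$, it follows from \eqref{eq:convex}, \eqref{eq:omega} and \eqref{eq:square} that
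\[
\sup_{0\le t\le1}|C_{j-1}'(t)-C_j(t)|_{\tr}=o(1),\qquad1\le j\le q+1 .
\]
Integrating repeatedly, we obtain, up to an error that is uniformly $o(1)$ in trace norm,
\[
C_0(t)=\sum_{j=0}^q\frac{t^j}{j!}\,C_j(0)+R(t),\qquad R(t):=\frac{t^{q+1}}{q!}\int_0^1(1-s)^q\,C_{q+1}(st)\dd s .
\]
As $C_{q+1}$ is nondecreasing, $R(t/2)\le2^{-q-1}R(t)$. Finally, (c) gives $|W^j_0-\Sym W^j_0|=o(1)$. So we may replace $C_j(0)/j!$ by $K_j=(\Sym W^j_0)(\Sym W^j_0)^*/j!$, which has rank at most $\dim\Sym^j\R^m$.
\end{proof}

\section{Random scales and the dimension estimate}\label{sec:count}

We now prove Theorem \ref{thm:B}. Theorem \ref{thm:A} follows from it by Bishop's volume comparison and \eqref{eq:euclid}.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Suppose that the theorem fails for some $d$ and $\varepsilon$. Then there is a sequence of manifolds $M$ as in the theorem, with $k\to\infty$, and of finite-dimensional subspaces $V\subset\mathcal H_d(M)$ whose dimensions $N$ satisfy
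\begin{equation}\label{eq:contra}
N\ge(1+\varepsilon)k^d/d!\quad\text{if }d\in\mathbb Z,\qquad N\ge\varepsilon k^d\quad\text{if }d\notin\mathbb Z .
\end{equation}
In both cases $N\ge c_0k^d$ for a fixed $c_0>0$. We always assume that $k$ is large.

{\bf Step 1: choice of scales.}
Consider the inner products $G_t(u,u')=P_t(uu')(o)$ on $V$, and put $\psi(t)=\frac1N\log\det G_t$ in a fixed basis. The function $\psi$ is nondecreasing. The growth condition gives $\psi(t)\le d\log t+C$ for $t\ge1$, with $C$ independent of $t$.

Put $\ell=\log k$ and $\lambda=\log\ell$. Let $a,b,c$ be uniformly distributed on $[0,L]$, $[\ell/2,3\ell/4]$ and $[\ell/8,\ell/4]$ respectively. We take them independent of each other and of a Brownian motion $X$ started at $o$. Define
\[
T=e^a,\qquad t=Te^{-b},\qquad\sigma=te^{c},\qquad t_0=t/\lambda,\qquad y=X_{t_0}.
\]
For large $k$ these times are ordered as follows:
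\[
3t_0\le t/2,\qquad 3t\le\sigma/\lambda,\qquad\lambda\sigma\le T/4,\qquad T\le kt/3 .
\]
We write $\EE$ for the expectation over $a,b,c$ and $X$, and keep $\E$ for the expectation with $a,b,c$ fixed. Each of the times above is $e^a$ multiplied by a factor that depends only on $b,c,k$ and lies in a compact subset of $(0,\infty)$. By Lemma \ref{lem:kappa} and the bound on $\psi$, we can choose $L$ so large, depending on $M$, $V$ and $k$, that
\begin{gather}
\EE\,\kappa(\rho)\le k+1\qquad\text{for }\rho\in\{2t_0,\ t,\ 2t,\ 3t,\ \sigma,\ T/2\},\label{eq:meankappa}\\
\EE[\psi(kt)-\psi(t)]\le d\log k+1,\qquad\EE[\psi(t)-\psi(t/2)]\le d\log2+1/k .\label{eq:meanpsi}
\end{gather}
We write $O_P(1)$ for a sequence of random variables that is bounded in probability, and $o_P(1)$ for one that tends to zero in probability. By Markov's inequality, a nonnegative variable has either property if a conditional expectation of it does.

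We also use an elementary averaging fact. If $\phi$ is monotone with values in $[0,A]$, and $x$ is uniform on an interval of length $l$, then the mean of $|\phi(x+h)-\phi(x)|$ is at most $Ah/l$.

{\bf Step 2: a chart at $y$ with about $k$ components.}
By Lemma \ref{lem:fisher}(3), $\E\tr J_{3t_0}(y)\le3\kappa(2t_0)$. So $\EE\tr J_{3t_0}(y)=O(k)$. The function $s\mapsto\tr J_s(y)$ is nonincreasing, and averaging in $c$ gives
\[
\EE\tr\bigl(J_{\sigma/\lambda}(y)-J_{\lambda\sigma}(y)\bigr)=O(k\log\lambda/\ell).
\]
Let $m$ be the integer of Lemma \ref{lem:rank} at $y$, with $s=\sigma/\lambda$. Since $T-t_0\ge\lambda\sigma$, the operator $J=J_{T-t_0}(y)$ satisfies
\begin{equation}\label{eq:tail}
\tr J=k\,O_P(1),\qquad\tail_m(J)=k\,o_P(1).
\end{equation}
Lemma \ref{lem:rank}, the Markov property, and Lemma \ref{lem:fisher}(3) for the times $t_0+s<\sigma<t_0+\lambda\sigma$ give
\[
\E\,m\le(1-10/\lambda)^{-2}\,\frac{\lambda\sigma\cdot\sigma\kappa(\sigma)}{(\sigma-t_0-s)(t_0+\lambda\sigma-\sigma)}\le(1+o(1))\,\kappa(\sigma).
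\]
Hence
\begin{equation}\label{eq:meanm}
\EE\,m\le(1+o(1))\,k .
\end{equation}

Apply Lemma \ref{lem:chart} at $y$, with $T-t_0$ in place of $T$, with $\tau=2t-t_0$ and with $\theta=1/\lambda$. For $\pi$ we use those of the $m$ largest eigenvalues of $J$ that are at least $1/\lambda$. By \eqref{eq:tail} and \eqref{eq:meanm},
\[
\tr(J(1-\pi))\le\tail_m(J)+m/\lambda=k\,o_P(1).
\]
To estimate $\eta$, put
\[
\phi(\rho)=\E\tr\bigl(T\,I_{T-\rho}(X_\rho)+T^2I_{T-\rho}(X_\rho)^2\bigr),\qquad 0\le\rho\le T/4 .
\]
By Lemma \ref{lem:fisher}, $\phi$ is nondecreasing, $\phi\le10\kappa(T/2)$, and $\E\,\eta\le\phi(2t)-\phi(t_0)$. Averaging in $b$ with $T$ fixed gives $\EE\,\eta=O(k\log\lambda/\ell)$. Since $\lambda^2(\log\lambda/\ell)^{1/2}\to0$, we obtain an $(m_0,\delta)$-chart at $y$ on $[0,\tau]$ with $m_0\le m$ and $\delta=k\,o_P(1)$.

From now on $e$ denotes the polar factor of this chart at time $\tau$, which corresponds to time $2t$ for the motion started at $o$. We have $(T-t_0)I_{T-2t}\ge J_{T-2t}\ge J_{kt/3}$. So \eqref{eq:capture} gives
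\begin{equation}\label{eq:captured}
P_\tau\bigl(\tr(J_{kt/3}(1-e^*e))\bigr)(y)=k\,o_P(1).
\end{equation}

{\bf Step 3: the harmonic map.}
Let $u_1,\dots,u_N$ be a basis of $V$ that is orthonormal for $G_{kt}$ and orthogonal for $G_t$. Put $\gamma_i=G_t(u_i,u_i)$. Applying \eqref{eq:harnack} to all linear combinations of the $u_i$, we get
\begin{equation}\label{eq:kernel}
\sum_iu_i^2\le e^{r^2/kt}.
\end{equation}
By \eqref{eq:expmoment}, $\sum_i\gamma_i\le2e^{2\kappa(t)/k}$. Jensen's inequality then gives
\[
\frac1N\sum_i\log_+(N\gamma_i)\le\log\Bigl(1+\sum_i\gamma_i\Bigr)\le2+\frac{2\kappa(t)}k .
\]
On the other hand, $\frac1N\sum_i\log(N\gamma_i)=\log N+\psi(t)-\psi(kt)$ has mean at least $\log c_0-1$, by \eqref{eq:meanpsi}. So the negative parts satisfy $\EE\frac1N\sum_i\log_-(N\gamma_i)\le C_0$, where $C_0$ depends only on $c_0$.

Fix $B>1$, and let $\beta$ be the proportion of indices with $N\gamma_i<1/B$. Then
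\begin{equation}\label{eq:beta}
\EE\,\beta\le C_0/\log B .
\end{equation}
Let $F:M\to H=\R^{(1-\beta)N}$ have components $u_i/\sqrt{N\gamma_i}$, where $i$ runs over the other indices. Then
\begin{equation}\label{eq:F}
P_t(FF^*)(o)=1/N,\qquad P_{kt}(FF^*)(o)\le B,\qquad|F|^2\le Be^{r^2/kt},
\end{equation}
the last by \eqref{eq:kernel}. Each discarded index contributes at most $1$ to the trace of $G_{t/2}$ with respect to $G_t$. By the inequality of arithmetic and geometric means,
\begin{equation}\label{eq:growth}
P_{t/2}|F|^2(o)\ge e^{\psi(t/2)-\psi(t)}-\beta .
\end{equation}

By \eqref{eq:poincare}, $t|DF|^2\le P_t|F|^2$. So \eqref{eq:F} and \eqref{eq:expmoment} give
\begin{equation}\label{eq:L4}
\E\bigl[t^2|DF(X_{2t})|^4\bigr]\le2B^2e^{12\kappa(3t)/k}=O_P(1).
\end{equation}
By \eqref{eq:convex}, it follows that $tP_t|DF|^2(o)$ and $tP_{t/2}|DF|^2(o)$ are $O_P(1)$. Since $t_0/t\to0$, Lemma \ref{lem:base} transfers the information at times $t$ and $t/2$ to the base point $y$. With $t_1=t-t_0$, and using $t_1/2\ge t/2-t_0$, we obtain
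\begin{equation}\label{eq:aty}
\bigl|P_{t_1}(FF^*)(y)-1/N\bigr|_{\tr}=o_P(1),\qquad P_{t_1/2}|F|^2(y)\ge e^{\psi(t/2)-\psi(t)}-\beta-o_P(1).
\end{equation}

{\bf Step 4: verification of \eqref{eq:adapted}.}
Let $s'=kt/3$, and let $u=\langle F,\xi\rangle$ with $|\xi|=1$. By \eqref{eq:harnack}, \eqref{eq:hyper} and \eqref{eq:F},
\[
P_{s'}(u^2)(z)\le e^{r(z)^2/2s'}\bigl(P_{s'}(u^4)(o)\bigr)^{1/2}\le Be^{r(z)^2/2s'} .
\]
By \eqref{eq:score}, $|Du(v)|^2\le P_{s'}(u^2)\,I_{s'}(v,v)$. Let
\[
\Omega=\bigl\{z:\ r(z)\le\E r(X_{2t})+\sqrt{kt}\bigr\},
\]
so that $r^2\le4t\kappa(2t)+2kt$ on $\Omega$. Taking the supremum over $\xi$, we find
\begin{equation}\label{eq:dominate}
DF^*DF\le\frac{B'}{kt}\,J_{kt/3}\quad\text{on }\Omega,\qquad B':=3Be^{3+6\kappa(2t)/k}=O_P(1).
\end{equation}
Set $w=\mathbf 1_\Omega\,DF\,e^*$. Since $J_{kt/3}\le1$ and $\tau\le2t$, we have $\tau\sup|w|_{\op}^2\le2B'/k$. Moreover,
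\[
t\,|DF-we|^2\le\frac{B'}k\tr\bigl(J_{kt/3}(1-e^*e)\bigr)+t\,|DF|^2\,\mathbf 1_{M\setminus\Omega}.
\]
Apply $P_\tau$ and evaluate at $y$. The first term becomes $o_P(1)$ by \eqref{eq:captured}. By \eqref{eq:conc}, the event $X_{2t}\notin\Omega$ has probability at most $e^{-k/4}$. So the second term becomes $o_P(1)$ by \eqref{eq:L4} and the Cauchy--Schwarz inequality. Thus $\tau P_\tau|DF-we|^2(y)=o_P(1)$.

{\bf Step 5: counting.}
Let $q=\lfloor d\rfloor$ and $\Theta=\min\{1,\binom{m+q}{q}/N\}$. We claim that
\begin{equation}\label{eq:main}
e^{\psi(t/2)-\psi(t)}\le\beta+2^{-q-1}(1+\Theta)+o_P(1).
\end{equation}
Suppose not. Then there is $p>0$ such that, along a subsequence, the left side exceeds $\beta+2^{-q-1}(1+\Theta)+p$ with probability at least $p$. Steps 2--4 involve finitely many $O_P(1)$ and $o_P(1)$ terms. So from each of these events we can select one outcome in such a way that the former terms stay bounded and the latter tend to zero. Proposition \ref{prop:taylor} applies to the selected sequence, and $t_1\le\tau/2$.

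Write $\hat C(s)=\sum_{j\le q}s^jK_j+R(s)$. Let $\Pi'\le\Pi$ be the orthogonal projections onto the sum of the ranges of the $K_j$ with $j\le q-1$, and with $j\le q$, respectively. Then
\[
\rank\Pi'=O(k^{q-1})=o(N),\qquad\rank\Pi\le\Theta N .
\]
As a quadratic form, $\hat C(t_1/2)$ is at most $\hat C(t_1)$ on all of $H$. It is at most $2^{-q}\hat C(t_1)$ on the range of $\Pi-\Pi'$, and at most $2^{-q-1}\hat C(t_1)$ on the range of $1-\Pi$. By \eqref{eq:aty}, $|\hat C(t_1)-1/N|_{\tr}=o(1)$. Therefore
\begin{align*}
P_{t_1/2}|F|^2(y)&\le\frac{\rank\Pi'}N+2^{-q}\,\frac{\rank\Pi}N+2^{-q-1}\,\frac{N-\rank\Pi}N+o(1)\\
&\le2^{-q-1}(1+\Theta)+o(1).
\end{align*}
Together with the second part of \eqref{eq:aty}, this contradicts the choice of the outcomes. So \eqref{eq:main} holds.

The quantities $e^{\psi(t/2)-\psi(t)}$, $\beta$ and $\Theta$ lie in $[0,1]$, so we may take expectations in \eqref{eq:main}. By Jensen's inequality, \eqref{eq:meanpsi} and \eqref{eq:beta},
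\[
2^{-d}\le\frac{C_0}{\log B}+2^{-q-1}\bigl(1+\liminf\EE\,\Theta\bigr).
\]
The variable $\Theta$ does not depend on $B$. Letting $B\to\infty$, we conclude that
\begin{equation}\label{eq:final}
\liminf\EE\,\Theta\ge2^{q+1-d}-1>0 .
\end{equation}

If $d\notin\mathbb Z$, then \eqref{eq:contra} and \eqref{eq:meanm} give $\Theta=k^{q-d}O_P(1)=o_P(1)$. This contradicts \eqref{eq:final}.

If $d\in\mathbb Z$, then \eqref{eq:final} says that $\Theta\to1$ in probability. Choose $\varepsilon'>0$ with $(1+\varepsilon')^d<1+\varepsilon$. By \eqref{eq:meanm}, the event $m\le(1+\varepsilon')k$ has probability at least $\varepsilon'/(1+\varepsilon')-o(1)$. On this event, \eqref{eq:contra} gives $\Theta\le(1+\varepsilon')^d/(1+\varepsilon)+o(1)$. This is again a contradiction.
\end{proof}

\section{Completion of the proof of Theorem \ref{thm:C}}\label{sec:closed}

The metric cone over $\Sigma$ is singular, so we apply Theorem \ref{thm:B} to a smooth manifold of one more dimension. Let $n\ge2$ and $f(\rho)=1-\rho^{1-n}$. Consider the generalized Riemannian Schwarzschild metric
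\[
g=f^{-1}\dd\rho^2+f\dd\vartheta^2+\rho^2g_\Sigma,\qquad\rho\ge1,\quad\vartheta\in\R\big/\tfrac{4\pi}{n-1}\mathbb Z .
\]
The period of $\vartheta$ is $4\pi/f'(1)$, so $g$ is a smooth complete metric on $M=\R^2\times\Sigma$, and $\rho$ is a smooth function on $M$. By the warped product formulas, the Ricci tensor on the $\R^2$ factor is the metric multiplied by $-\frac12f''-\frac n{2\rho}f'=0$. The mixed terms vanish. On the factor $\Sigma$ it is
\[
\Ric_\Sigma-\bigl(\rho f'+(n-1)f\bigr)g_\Sigma=\Ric_\Sigma-(n-1)g_\Sigma\ge0 .
\]
The volume form is $\rho^n\dd\rho\dd\vartheta\dd\!\vol_\Sigma$, and $\rho$ is comparable to $1+r$. Hence $\vol B(o,R)=O(R^{n+1})$.

Suppose that $-\Delta_\Sigma\varphi=\alpha(\alpha+n-1)\varphi$ with $0\le\alpha\le d$. The function $\chi(\rho)\varphi$ is harmonic on $M$ if
\[
(\rho^nf\chi')'=\alpha(\alpha+n-1)\,\rho^{n-2}\chi .
\]
This equation has a regular singular point at $\rho=1$, with both exponents zero. So it has a solution $\chi_\alpha$ that is analytic on $[1,\infty)$ with $\chi_\alpha(1)=1$. Infinity is also a regular singular point, with growth exponents $\alpha$ and $1-n-\alpha<\alpha$. Thus $\chi_\alpha=O(\rho^\alpha)$, and $\chi_\alpha\varphi\in\mathcal H_d(M)$. These harmonic functions restrict to the given eigenfunctions on $\{\rho=1\}$, so
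\[
\mathcal N_\Sigma\bigl(d(d+n-1)\bigr)\le h_d(M).
\]
Since $\mathcal N_{\mathbb S^n}(d(d+n-1))=h_d(\R^{n+1})$, Theorem \ref{thm:C} follows from \eqref{eq:euclid} and Theorem \ref{thm:B} with $k=n+1$. \qed

\end{document}
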